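\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bddlin}{\mathscr L}
\newcommand{\cpt}{\mathscr K}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

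\begin{document}

\title[Subspaces and quotients of UMD spaces]
{A common exponent for subspaces and quotients of UMD spaces,\\
and the scalar-plus-compact problem in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Although the UMD property is local, we show that it links the infinite-dimensional subspaces of a Banach space to its quotients. Every infinite-dimensional UMD space has, for one and the same $p\in(1,\infty)$, a subspace and a quotient with subsymmetric bases that satisfy upper $r$-estimates and lower $s$-estimates for all $r<p<s$. A key tool is a duality theorem for the iterated $\ell^p$ spaces found in a space and in its dual.

As an application, we settle the scalar-plus-compact problem inside $L^p$. Every infinite-dimensional subspace of $L^p$, $1\le p<\infty$, and every infinite-dimensional quotient of $L^p$, $1<p<\infty$, carries an operator that is not a compact perturbation of a multiple of the identity. No approximation property is assumed. The same holds for every UMD space which, together with its dual, is saturated with $\ell^q$ spaces. For arbitrary UMD spaces, we reduce the problem to a question about subsymmetric bases, which we leave open.
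\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Following the work of Burkholder \cite{Burk83} and Bourgain \cite{Bou}, the unconditionality of martingale differences (UMD) has become the standard assumption on the target space in vector-valued harmonic analysis. It depends only on finite-dimensional subspaces. This paper concerns its consequences for the infinite-dimensional structure of a space, and in particular for its supply of operators.

This issue arises in the work of Hyt\"onen, Li, Yang and Yuan \cite{HLYY} on operator-valued $A_p$ weights. To construct such weights on a given space $X$, one needs operators on $X$, and \cite[Section 1.2 and Remark 10.3]{HLYY} points out two possible obstacles. The space may be indecomposable, as in \cite{Fer,GM}. It may even have the \emph{scalar-plus-compact property}, meaning that every operator is a compact perturbation of a multiple of the identity. The first space of the latter kind is due to Argyros and Haydon \cite{AH}, and a reflexive one was recently constructed by Wang and Zhu \cite{WZ}. In \cite{HLYY}, both obstacles are bypassed by finite-dimensional constructions, and the question is raised whether the first one can occur under UMD. We are concerned with the second.

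We will show that, for an infinite-dimensional UMD space $X$,
\begin{enumerate}[\rm(i)]
\item\label{it:1} the iterated $\ell^p$ spaces found in $X$ and in $X^*$ obey a duality theorem;
\item\label{it:2} $X$ has a subspace and a quotient with the same sharp exponent;
\item\label{it:3} under further hypotheses, satisfied by all subspaces and quotients of $L^p$ for $1<p<\infty$, the space $X$ carries many non-compact operators.
\end{enumerate}
Points \eqref{it:1} and \eqref{it:2} hold without any additional assumption. We do not know whether the hypotheses in \eqref{it:3} can be dropped, and we do not address decomposability. The three points are explained below and then proved in Parts \ref{part:1}, \ref{part:2} and \ref{part:3}, respectively.

\subsection{Iterated $\ell^p$ spaces}

Let $\Sigma_D(X)$ be the set of vectors $(1/p_1,\ldots,1/p_D)$ for which $\ell^{p_D}(\cdots(\ell^{p_1}))$ is finitely representable in $X$, up to a fixed constant. We prove
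\begin{enumerate}[\rm(a)]
\item a version of Krivine's theorem on $D$ levels (Theorem \ref{thm:Krivine});
\item the identity $\conv\Sigma_D(X)=\conv(\one-\Sigma_D(X^*))$ (Theorem \ref{thm:duality}).
\end{enumerate}
For $D=1$, the identity is the classical duality between the type and cotype indices, which combines \cite{Kri,MP} with Pisier's $K$-convexity theorem \cite{Pis}. The convex hulls are needed already in this case, as $X=L^t$ with $t\neq2$ shows. Our proofs use approximate eigenvectors, as in Lemberg's approach \cite{Lem} to Krivine's theorem, and Pisier's estimate for commuting projections.

\subsection{The common exponent}

We say that an unconditional basis \emph{has exponent $p$} if, whenever $1\le r<p<s<\infty$,
\begin{equation}\label{eq:exponent}
 c_s\Big(\sum_i\|x_i\|^s\Big)^{1/s}\le\Big\|\sum_i x_i\Big\|\le C_r\Big(\sum_i\|x_i\|^r\Big)^{1/r}
\end{equation}
for all finite families of disjointly supported vectors. Our main structural result (Theorem \ref{thm:main}) is that every infinite-dimensional UMD space has a subspace and a quotient with subsymmetric bases of the same exponent.

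The difficulty is to obtain the \emph{same} exponent. Local duality does not give it: the exponent $q\ne r$ of the blocks in $(\sum_n\ell^q_n)_{\ell^r}$ is carried by no infinite-dimensional subspace. Nor can one first stabilise the structure by passing to a subspace, since its quotients need not be quotients of $X$.

We select exponents one level at a time, alternately as large and as small as possible. By duality, this produces matching sequences in $X$ and $X^*$. By a theorem of Qiu \cite{Qiu} on iterated $L^p(L^q)$ spaces, UMD forces the sequences to converge. We then build a spreading model on top of the resulting iterated spaces, in a step related to the stabilisation method of \cite{ORS}. A second use of UMD realises this spreading model as a subspace.

\subsection{Non-compact operators}

Let $X$ be infinite-dimensional. We show in Theorem \ref{thm:operators} that $X$ fails the scalar-plus-compact property if it is
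\begin{enumerate}[\rm(a)]
\item a subspace of $L^t$, $1\le t<\infty$; or
\item a quotient of $L^t$, $1<t<\infty$; or
\item a UMD space such that every infinite-dimensional subspace of $X$ and of $X^*$ contains some $\ell^q$.
\end{enumerate}
In each case, $\bddlin(X)$ contains a copy of $\ell^\infty$ in which only the elements of $c_0$ are compact. For every UMD space, we obtain a family of diagonal operators with $\ell^u$ in place of $\ell^\infty$, for all $u<\infty$ simultaneously (Corollary \ref{cor:all}).

For reflexive subspaces of $L^t$ with the approximation property, non-compact operators come from the unconditional expansions of the identity found by Feder \cite{Fed}. For $t\ge2$, they come from the complemented subspaces of Kadec and Pe{\l}czy\'nski \cite{KP}. Neither method covers general subspaces of $L^t$ with $t<2$, which may fail even the compact approximation property \cite{Sza}. Aldous \cite{Ald} found a copy of $\ell^q$ in every such space (see also \cite{GL,KM}), but one also needs a non-compact operator from the whole space into that same $\ell^q$. Other sufficient conditions for non-trivial operators, on a space or on one of its subspaces, are given in \cite{AOST,Bea,Schl}.

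\part{Iterated $\ell^p$ spaces}\label{part:1}

\section{Main definitions}

Banach spaces are real; see Remark \ref{rem:complex} for complex scalars. In Parts \ref{part:1} and \ref{part:2}, $X$ is an infinite-dimensional UMD space, and $\beta$ bounds the $\pm1$ martingale transforms in $L^2(X)$. We use freely that $X^*$ is also UMD, and that both spaces are superreflexive, with non-trivial type and finite cotype \cite{HNVW}. We fix a free ultrafilter $\U$ on $\N=\{1,2,\ldots\}$. The symbol $\lim$ refers to $\U$ unless another ultrafilter is indicated.

A norm on $c_{00}(\Gamma)$ is a \emph{lattice norm} if $|x|\le|y|$ implies $\|x\|\le\|y\|$. We call it \emph{representable in $X$} if, for all $\eps>0$, the span of any finitely many unit vectors $e_\gamma$ is $(4+\eps)$-isomorphic to a subspace of $X$.

\begin{remark}\label{rem:restr}
Let $\psi$ be a convex function on $c_{00}(\Gamma)$ that \emph{respects restrictions}, in the sense that $\psi(\one_Fx)\le\psi(x)$ for all $F\subseteq\Gamma$. If $0\le x\le y$, then $x$ is a convex combination of restrictions of $y$. Hence $\psi$ is monotone on the positive cone.

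If $\psi=N$ is a norm, it follows that $x\mapsto N(|x|)$ is a lattice norm. Splitting $x$ into its positive and negative parts gives
\begin{equation}\label{eq:abs}
 \tfrac12N(|x|)\le N(x)\le 2N(|x|).
\end{equation}
Thus this lattice norm is representable in $X$ whenever $N$ is finitely representable in $X$.
\end{remark}

\begin{definition}
For $\lambda\in(0,1]^D$ and $x\in c_{00}(\Q^D)$, let $\|x\|_\lambda$ be obtained by taking the $\ell^{1/\lambda_1}$ norm in the first variable, then the $\ell^{1/\lambda_2}$ norm in the second, and so on. We write $\ell_\lambda$ for the resulting space, and set
\[
 \Sigma_D(X):=\{\lambda\in(0,1]^D:\ \|\cdot\|_\lambda\text{ is representable in }X\}.
\]
\end{definition}

\begin{lemma}\label{lem:basic}
The set $\Sigma_D(X)$ is a non-empty compact subset of $(0,1)^D$. If $\lambda\in\Sigma_D(X)$, then deleting coordinates of $\lambda$, or repeating its last coordinate, gives an element of the corresponding set $\Sigma_{D'}(X)$.
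\end{lemma}

\begin{proof}
Dvoretzky's theorem gives $(\frac12,\ldots,\frac12)\in\Sigma_D(X)$. Type and cotype keep the coordinates away from $0$ and $1$. The set is closed because $\|x\|_\lambda$ is continuous in $\lambda$. Deleting a coordinate amounts to taking a sublattice, and repetition is possible because $\ell^p(\ell^p)=\ell^p$.
\end{proof}

\begin{definition}
For distinct $\omega,\omega'\in\Q^D$, consider the largest $d$ with $\omega_d\ne\omega'_d$, together with the sign of $\omega_d-\omega_d'$. An injection from a subset of $\Q^D$ into $\Q^D$ is \emph{admissible} if it preserves these two data for every pair of points. A lattice norm on $c_{00}(\Q^D)$ is \emph{hierarchical} if it is unchanged when the support of a vector is moved by an admissible map.
\end{definition}

Translations are admissible, as are maps that apply a strictly increasing function to one coordinate. The norms $\|\cdot\|_\lambda$ are hierarchical.

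For $n\in\N^D$, we write $[n]:=\prod_d\{0,\ldots,n_d-1\}$, $|n|:=\prod_dn_d$ and $n^\lambda:=\prod_d n_d^{\lambda_d}$. Logarithms, exponentials and integer parts of vectors are taken coordinatewise. The \emph{growth function} of a hierarchical norm is
\[
 \Phi(n):=\log\big(\|\one_{[n]}\|/\|e_0\|\big).
\]
It is non-decreasing in each variable, and multiplying one variable by $k\in\N$ increases it by at most $\log k$. Hence
\begin{equation}\label{eq:Lip}
 |\Phi(n)-\Phi(n')|\le|\log n-\log n'|_1+D\log2.
\end{equation}

\section{Krivine's theorem on several levels}

The goal of this section is the following bound for growth functions.

\begin{theorem}\label{thm:Krivine}
Let $\|\cdot\|_m$, $m\in\N$, be hierarchical norms on $c_{00}(\Q^D)$ that are representable in $X$, with growth functions $\Phi_m$. Then, for all $\sigma,\sigma'\in(0,\infty)^D$,
\[
 \lim_m\frac{\Phi_m(\lceil e^{m\sigma'}\rceil)-\Phi_m(\lceil e^{m\sigma}\rceil)}{m}
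 \le\max_{\lambda\in\Sigma_D(X)}\pair{\sigma'-\sigma}{\lambda}.
\]
\end{theorem}

By \eqref{eq:Lip}, the functions $f_m(t):=m^{-1}\Phi_m(\lceil e^{mt}\rceil)$ converge along $\U$, locally uniformly on $(0,\infty)^D$, to a Lipschitz function $f$. We will show that all gradients of $f$ belong to $\Sigma_D(X)$.

On vectors supported in $[0,1)^D$, define linear operators by
\[
 A_{d,k}e_t:=\sum_{j=0}^{k-1}e_{(t_1,\ldots,(t_d+j)/k,\ldots,t_D)},\qquad 1\le d\le D,\quad k\in\N.
\]
These operators commute, they satisfy $A_{d,k}A_{d,k'}=A_{d,kk'}$, and $\|A_{d,k}\|\le k$ in every hierarchical norm. If $A_n:=\prod_dA_{d,n_d}$, then $A_ne_0$ is an admissible image of $\one_{[n]}$.

\begin{lemma}\label{lem:eigen}
Suppose that $f$ is differentiable at $t_0$, with gradient $\lambda$. For every $\eps>0$, there are $m\in\N$ and a vector $u\ge0$, supported in $[0,1)^D$, with $\|u\|_m=1$ and
\[
 \|A_{d,k}u-k^{\lambda_d}u\|_m\le\eps\qquad\text{for all }d\le D\text{ and }k\in\{2,3\}.
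\]
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$. For a vector $\alpha=(a_1,b_1,\ldots,a_D,b_D)$ of non-negative integers, let $n(\alpha):=(2^{a_d}3^{b_d})_{d=1}^D$. Given $m$, let $\alpha^0$ have the entries $a_d=b_d=\lfloor mt_{0,d}/\log6\rfloor$, so that $\log n(\alpha^0)=mt_0+O(1)$. Put
\[
 v_\alpha:=c\,n(\alpha)^{-\lambda}A_{n(\alpha)}e_0,
\]
where $c>0$ is chosen so that $\|v_{\alpha^0}\|_m=1$. With $t_\alpha:=m^{-1}\log n(\alpha)$, we have
\[
 \log\|v_\alpha\|_m=m\big[f_m(t_\alpha)-f_m(t_{\alpha^0})-\pair{\lambda}{t_\alpha-t_{\alpha^0}}\big].
\]
Choose $\delta>0$ small and put $R:=\lfloor\delta m\rfloor$. By differentiability and locally uniform convergence, there are arbitrarily large $m$ such that
\[
 \|v_\alpha\|_m\le e^{\eta R/2}\qquad\text{whenever }|\alpha-\alpha^0|_\infty\le R.
\]

Let $w(\alpha):=e^{-\eta|\alpha-\alpha^0|_\infty}$ if $|\alpha-\alpha^0|_\infty<R$, and $w(\alpha):=0$ otherwise. The vector $u:=\sum_\alpha w(\alpha)v_\alpha$ satisfies $u\ge v_{\alpha^0}$, so $\|u\|_m\ge1$. For $k\in\{2,3\}$, the operator $k^{-\lambda_d}A_{d,k}$ maps $v_\alpha$ to $v_{\alpha+\iota}$, where $\iota$ is a coordinate unit vector. Therefore
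\[
 k^{-\lambda_d}A_{d,k}u-u=\sum_\alpha\big(w(\alpha-\iota)-w(\alpha)\big)v_\alpha.
\]
If both weights are non-zero, the coefficient has modulus at most $2\eta w(\alpha)$. Since $v_\alpha\ge0$, these terms contribute at most $2\eta\|u\|_m$. The remaining terms contribute at most $(2R+1)^{2D}e^{-\eta(R-1)}e^{\eta R/2}$, which is less than $\eta$ for large $m$. It remains to take $\eta$ small and to normalise $u$.
\end{proof}

If $u$ is supported in $[0,1)^{D'}$ with $D'\ge D$, and $x\in c_{00}(\Z^D)$, we write
\[
 x\circledast u:=\sum_{\omega\in\Z^D}x(\omega)\,u(\cdot-\omega),
\]
where $\omega$ is padded with zeros at the end. The next lemma is stated for general functions, rather than norms, in view of a second application in Section \ref{sec:spreading}.

\begin{lemma}\label{lem:merge}
Let $\lambda\in(0,1]^D$. For all large $m$, let $D_m\ge D$, let $\|\cdot\|_m$ be a hierarchical norm on $c_{00}(\Q^{D_m})$, and let $u_m\ge0$ be a unit vector supported in $[0,1)^{D_m}$. Suppose that
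\[
 \|A_{d,k}u_m-k^{\lambda_d}u_m\|_m\to0\qquad\text{for }d\le D\text{ and }k\in\{2,3\}.
\]
Let $\psi_m:c_{00}(\Q^{D_m})\to\R$ be invariant under admissible maps, monotone on the positive cone and $4$-Lipschitz for $\|\cdot\|_m$, with $\psi_m(0)$ bounded. Then $\psi(x):=\lim_m\psi_m(x\circledast u_m)$ satisfies
\[
 \psi(x)=\psi(\|x\|_\lambda e_0)\qquad\text{for all }0\le x\in c_{00}(\Z^D).
\]
\end{lemma}

\begin{proof}
The function $\psi$ is monotone on the positive cone and Lipschitz for the $\ell^1$ norm. If $\phi$ is an admissible map between subsets of $\Z^D$, then so is $\omega+t\mapsto\phi(\omega)+t$, where $t\in[0,1)^{D_m}$. Thus $\psi$ is invariant under admissible maps.

Let $\G:=\{2^a3^b:a,b\ge0\}$. The approximate eigenvalue relation extends to all $k\in\G$. Fix $d\le D$, $k\in\G$ and $\omega\in\Z^D$, and let $\delta_d$ be the $d$th coordinate vector. Suppose that no point $\omega'$ in the support of $x'$ satisfies both $\omega'_e=\omega_e$ for all $e>d$ and $\omega_d\le\omega'_d<\omega_d+k$. We claim that
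\begin{equation}\label{eq:merge}
 \psi\Big(x'+c\sum_{j=0}^{k-1}e_{\omega+j\delta_d}\Big)=\psi\big(x'+ck^{\lambda_d}e_\omega\big).
\end{equation}
Indeed, consider the map that fixes the support of $x'\circledast u_m$ and, on the other $k$ translates of $u_m$, compresses the $d$th coordinate affinely from $[\omega_d,\omega_d+k)$ to $[\omega_d,\omega_d+1)$. It is admissible by the assumption on $x'$. It turns the sum of these translates into $(A_{d,k}u_m)(\cdot-\omega)$. The eigenvalue relation now gives \eqref{eq:merge}.

Suppose that $x\ge0$ is supported where $\omega_1=\cdots=\omega_{d-1}=0$. Fix the coordinates of index greater than $d$, and let $c_1,\ldots,c_J$ be the non-zero values of $x$ on this line, in order. Keeping the rest of $x$ fixed, $\psi$ depends only on this ordered list; call its value $\Psi(c_1,\ldots,c_J)$. For $\tau>0$, let $k_j$ be the least element of $\G$ with $\tau k_j^{\lambda_d}\ge c_j$. Let $k_-\le\sum_jk_j\le k_+$ be the nearest elements of $\G$. By \eqref{eq:merge} and monotonicity,
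\[
 \Psi(\tau k_-^{\lambda_d})\le\Psi(\underbrace{\tau,\ldots,\tau}_{\sum_jk_j})
 =\Psi(\tau k_1^{\lambda_d},\ldots,\tau k_J^{\lambda_d})\le\Psi(\tau k_+^{\lambda_d}).
\]
The ratio of consecutive elements of $\G$ tends to $1$. Letting $\tau\to0$ therefore gives $\Psi(c_1,\ldots,c_J)=\Psi(\|c\|_{\ell^{1/\lambda_d}})$. Thus each line can be replaced by a single point with $\omega_d=0$. Doing this for $d=1,\ldots,D$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Krivine}]
Let $\lambda$ be the gradient of $f$ at a point of differentiability. By \eqref{eq:Lip}, $\lambda_d\le1$. If $X$ has cotype $q$, then the norms $\|\cdot\|_m$ satisfy a uniform lower $q$-estimate for disjoint vectors. Multiplying a variable by $k$ thus increases $\Phi_m$ by at least $q^{-1}\log k-C$, and so $\lambda_d\ge1/q$.

Lemma \ref{lem:eigen} provides indices $m_j$ and unit vectors $u_j$ to which Lemma \ref{lem:merge} applies, with $\psi_j=\|\cdot\|_{m_j}$. Hence $\lim_j\|x\circledast u_j\|_{m_j}=\|x\|_\lambda$ for all $x\in c_{00}(\Z^D)$, and $\lambda\in\Sigma_D(X)$.

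By the theorems of Rademacher and Fubini, for almost every small $h$, the function $f$ is differentiable at almost every point of the segment $[\sigma+h,\sigma'+h]$. Integrating along such a segment and letting $h\to0$ bounds $f(\sigma')-f(\sigma)$ as claimed.
\end{proof}

\section{Duality}\label{sec:duality}

In this section, we prove the following theorem, where $\one=(1,\ldots,1)$.

\begin{theorem}\label{thm:duality}
For every $D\in\N$, the sets $\Sigma_D(X)$ and $\one-\Sigma_D(X^*)$ have the same convex hull.
\end{theorem}

\subsection{Iterated ultrapowers}

Let $Y$ be superreflexive and $I=\{i_1\prec\cdots\prec i_k\}$ a finite ordered set. We denote by $Y^I$ the space of bounded functions $f:\N^I\to Y$, modulo those of norm zero, where
\[
 \|f\|:=\lim_{n_{i_1}}\cdots\lim_{n_{i_k}}\|f(n)\|.
\]
This is an ultrapower of $Y$. The same iterated limit defines a norming pairing with $(Y^*)^I$, and extends every convex Lipschitz function $\phi:Y\to\R$ to $Y^I$. For $J\subseteq I$, we identify $Y^J$ with the subspace of functions that depend only on the variables in $J$.

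\begin{lemma}\label{lem:proj}
There are commuting projections $P_i$, $i\in I$, on $Y^I$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $P_i$ maps $Y^J$ onto $Y^{J\setminus\{i\}}$ for each $J\subseteq I$, and its restriction to $Y^J$ does not depend on $I$.
\item $\phi(P_if)\le\phi(f)$ for every convex Lipschitz $\phi$. In particular, $P_i$ is contractive.
\item $\pair{P_if}{g}=\pair{f}{P_ig}$ for $g\in(Y^*)^I$.
\end{enumerate}
They also commute with the pointwise action of bounded operators.
\end{lemma}

\begin{proof}
Let $f\in Y^J$ and $i\in J$. Fix the variables preceding $i$, and view $f$ as a bounded sequence, indexed by $n_i$, in the reflexive space $Y^{\{j\in J:j\succ i\}}$. Taking its weak limit along $\U$ defines $P_if\in Y^{J\setminus\{i\}}$. If $i\notin J$, put $P_if:=f$. Weak lower semicontinuity gives (ii), and weak continuity gives the last assertion.

By construction, $\pair{P_if}{g}=\pair{f}{g}$ for all $g\in(Y^*)^{I\setminus\{i\}}$. This identity determines $P_if$ within $Y^{I\setminus\{i\}}$. It follows that $P_i$ is a well-defined linear projection satisfying (i) and (iii). Finally, $P_iP_jf$ and $P_jP_if$ lie in $Y^{I\setminus\{i,j\}}$, and both act on $(Y^*)^{I\setminus\{i,j\}}$ as $f$ does. Hence they are equal.
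\end{proof}

We need the following form of Pisier's theorem.

\begin{theorem}[\cite{Pis}; see also \cite{Mau}]\label{thm:Pisier}
If $Z$ has non-trivial type, there is a constant $\kappa$ such that, for every finite family of commuting contractive projections $\Pi_j$ on $Z$,
\[
 \Big\|\sum_i(\mathrm{Id}-\Pi_i)\prod_{j\ne i}\Pi_j\Big\|\le\kappa.
\]
\end{theorem}

This operator is the coefficient of $e^{-z}$ in $\prod_j(\Pi_j+e^{-z}(\mathrm{Id}-\Pi_j))$. Pisier shows that the product is uniformly bounded on a sector, and the stated bound follows by integration over a vertical segment of length $2\pi$. Applying the theorem to the $\ell^2$ sum of the spaces $Y^{\{1,\ldots,k\}}$, $k\in\N$, we obtain a single constant for all $Y^I$.

\subsection{Arrays}

An \emph{array} in $Y$ is an element $y\in Y^{\{D\prec\cdots\prec1\}}$ with $P_1y=0$. Thus it is a function of $(n_1,\ldots,n_D)$ that is weakly null in $n_1$.

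Let $F\subset\Q^D$ be finite. Its \emph{nodes of level $d$} are the tails $\omega^{(d)}:=(\omega_d,\ldots,\omega_D)$ of its points. In particular, the nodes of level $1$ are the points themselves. We say that $\nu'$ \emph{lies below} $\nu$ if $\nu$ is a tail of $\nu'$, equality being allowed. Let $I$ be the set of all nodes. We order it so that a node precedes all other nodes below it, and any remaining pair is compared at the largest index where its members differ. For an array $y$, define elements of $Y^I$ by
\[
 y[\omega](n):=y(n_{\omega^{(1)}},\ldots,n_{\omega^{(D)}}),\qquad
 y[x]:=\sum_{\omega\in F}x(\omega)y[\omega].
\]

An admissible map induces an order isomorphism of the sets of nodes. Moreover, $P_\omega$ annihilates $y[\omega]$ and fixes $y'[\omega']$ for every array $y'$ and every $\omega'\ne\omega$. Hence, for arrays $y_\omega$ and a convex Lipschitz function $\phi$, the quantity
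\begin{equation}\label{eq:array}
 \phi\Big(\sum_{\omega\in F}y_\omega[\omega]\Big)
\end{equation}
is unchanged when the positions are moved admissibly, and does not increase when terms are omitted. By Remark \ref{rem:restr}, every non-zero array thus defines a hierarchical norm $x\mapsto\|y[|x|]\|$ that is representable in $Y$.

Conversely, let $\lambda\in\Sigma_D(X)$, and let $Y$ be the ultrapower of $X$ along $\U$. Then $\ell_\lambda$ embeds into $Y$ with distortion at most $4$. The images $y(n)$ of the unit vectors $e_n$, $n\in\N^D$, form an array, since $\lambda_1<1$. In the iterated limit, only assignments $\nu\mapsto n_\nu$ that increase along $I$ matter. For these, the map $\omega\mapsto(n_{\omega^{(d)}})_{d=1}^D$ is admissible. After scaling, we therefore have
\begin{equation}\label{eq:tower}
 \|x\|_\lambda\le\|y[x]\|\le4\|x\|_\lambda\qquad\text{for all }x\in c_{00}(\Q^D).
\end{equation}

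\begin{lemma}\label{lem:norming}
For every array $y$ in $Y$ and every $n\in\N^D$, there is an array $z$ in $Y^*$ with
\[
 |n|\pair{y}{z}=\|y[\one_{[n]}]\|,\qquad\|z[\one_{[n]}]\|\le(2\kappa)^D,
\]
where $\kappa$ depends only on $Y$.
\end{lemma}

\begin{proof}
Let $I$ be the set of nodes of $[n]$, and choose $g$ in the unit ball of $(Y^*)^I$ that norms $y[\one_{[n]}]$. For $\nu\in I$, let $\Pi_\nu$ be the product of the $P_{\nu'}$ over all $\nu'$ below $\nu$. Let $R_d$ be the operator of Theorem \ref{thm:Pisier} for the family of the $\Pi_\nu$ with $\nu$ of level $d$.

The projections $Q_S:=\prod_{\nu\in S}(\mathrm{Id}-P_\nu)\prod_{\nu\notin S}P_\nu$, $S\subseteq I$, annihilate each other and sum to the identity. The operator $R_d$ is the sum of those $Q_S$ for which exactly one node of level $d$ has an element of $S$ below it. Hence $R_1\cdots R_D$ is the sum of those $Q_S$ for which $S$ contains exactly one point $\omega\in[n]$ and otherwise only tails of $\omega$. It follows that
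\[
 R_1\cdots R_Dg=\sum_{\omega\in[n]}g_\omega,\qquad
 g_\omega:=(\mathrm{Id}-P_\omega)\prod_{\nu\text{ not a tail of }\omega}P_\nu\,g.
\]
Each $g_\omega$ has the form $z_\omega[\omega]$ for an array $z_\omega$ in $Y^*$. We have $\|\sum_\omega z_\omega[\omega]\|\le\kappa^D$, and Lemma \ref{lem:proj}(iii) gives $\pair{y[\omega]}{g}=\pair{y}{z_\omega}$. Thus $z:=|n|^{-1}\sum_\omega z_\omega$ satisfies the required identity.

Denoting coordinatewise addition modulo $n$ by $\oplus$, we can write
\[
 z[\one_{[n]}]=\frac1{|n|}\sum_{a\in[n]}\sum_{\omega\in[n]}z_{\omega\oplus a}[\omega].
\]
For fixed $a$, the set $[n]$ splits into at most $2^D$ boxes, on each of which $\omega\mapsto\omega\oplus a$ is a translation. By the two properties of \eqref{eq:array}, each box contributes at most $\kappa^D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
Let $\lambda\in\Sigma_D(X)$, and take $y$ as in \eqref{eq:tower}. By superreflexivity, $Y^*$ is an ultrapower of $X^*$. Given $\theta\in\R^D$, choose $\sigma,\sigma'\in(0,\infty)^D$ with $\sigma'-\sigma=\theta$. For $m\in\N$, put $n:=\lceil e^{m\sigma}\rceil$ and $n':=\lceil e^{m\sigma'}\rceil$. Let $z$ be given by Lemma \ref{lem:norming} for this $n$.

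Applying $P_\omega$ shows that $\pair{y[\omega]}{z[\omega']}=0$ for $\omega\ne\omega'$. Consequently,
\[
 4(n')^\lambda\,\|z[\one_{[n']}]\|\ge\pair{y[\one_{[n']}]}{z[\one_{[n']}]}=|n'|\pair yz\ge\frac{|n'|}{|n|}\,n^\lambda.
\]
The growth function $\Phi_m$ of the hierarchical norm defined by $z$ therefore satisfies
\[
 \Phi_m(n')-\Phi_m(n)\ge m\pair{\theta}{\one-\lambda}-O(1).
\]
By Theorem \ref{thm:Krivine} for $X^*$, some $\mu\in\Sigma_D(X^*)$ has $\pair\theta\mu\ge\pair{\theta}{\one-\lambda}$. Since $\theta$ is arbitrary, $\one-\lambda\in\conv\Sigma_D(X^*)$. Exchanging $X$ and $X^*$ gives the other inclusion.
\end{proof}

\part{The common exponent}\label{part:2}

\section{Extremal sequences of exponents}

This part is devoted to the following result.

\begin{theorem}\label{thm:main}
For every infinite-dimensional UMD space $X$, there is $p\in(1,\infty)$ such that $X$ has a subspace with a subsymmetric basis of exponent $p$, and $X^*$ has a subspace with a subsymmetric basis of exponent $p'$. In particular, $X$ has a subspace and a quotient with subsymmetric bases of the same exponent $p$.
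\end{theorem}

We begin by finding $p$. For a sequence $(\lambda_d)_{d\ge1}$, write $\lambda^{D}:=(\lambda_1,\ldots,\lambda_D)$.

\begin{definition}
A sequence $(\lambda_d)_{d\ge1}$ is \emph{terminal for $X$, with exponent $p$}, if $\lambda^{D}\in\Sigma_D(X)$ for all $D$, and no number $\mu\ne1/p$ satisfies $(\lambda^{D},\mu)\in\Sigma_{D+1}(X)$ for all $D$.
\end{definition}

\begin{theorem}[\cite{Qiu}]\label{thm:Qiu}
Let $1<r\ne s<\infty$, $E_0:=\R$ and $E_{k+1}:=\ell^r_2(\ell^s_2(E_k))$. Then the UMD constants of $E_k$ tend to infinity.
\end{theorem}

\begin{proposition}\label{prop:terminal}
There are $p\in(1,\infty)$ and a sequence $(\lambda_d)$ that is terminal for $X$ with exponent $p$, such that $(1-\lambda_d)$ is terminal for $X^*$ with exponent $p'$.
\end{proposition}

\begin{proof}
Order $\R^D$ lexicographically, starting from the first coordinate, with the usual order in odd coordinates and the reverse order in even ones. The maximum of a compact set in this order is also the maximum of its convex hull. By Theorem \ref{thm:duality}, the sets $\Sigma_D(X)$ and $\one-\Sigma_D(X^*)$ thus have the same maximum. By Lemma \ref{lem:basic}, these maxima are the initial parts $\lambda^D$ of a single sequence.

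If $(\lambda^{d-1},\mu)$ belongs to $\Sigma_d(X)$ or to $\one-\Sigma_d(X^*)$, then maximality gives
\begin{equation}\label{eq:squeeze}
 \mu\le\lambda_d\quad\text{for odd }d,\qquad\mu\ge\lambda_d\quad\text{for even }d.
\end{equation}
By deleting coordinates, this applies to $\mu=\lambda_e$ for every $e>d$. Hence the odd terms decrease to some $b$, and the even terms increase to some $a\le b$, where $a,b\in(0,1)$.

For each $k$, the vectors $(\lambda_{2j+1},\ldots,\lambda_{2j+2k})\in\Sigma_{2k}(X)$ converge to $(b,a,\ldots,b,a)$ as $j\to\infty$. This limit also belongs to $\Sigma_{2k}(X)$, so the corresponding iterated space has UMD constant at most $4\beta$. Theorem \ref{thm:Qiu} forces $a=b=:1/p$. Both assertions now follow from \eqref{eq:squeeze}.
\end{proof}

\section{From iterated spaces to spreading models}\label{sec:spreading}

A lattice norm on $c_{00}(\N)$ is \emph{spreading} if it is invariant under increasing maps of the support.

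\begin{proposition}\label{prop:spreading}
Suppose that $X$ has a terminal sequence with exponent $p$. Then there are a spreading lattice norm $\|\cdot\|_E$ of exponent $p$, representable in $X$ and with $\|e_1\|_E\ge1$, and a weakly null sequence $(v_n)$ in $X$, such that
\begin{equation}\label{eq:model}
 \tfrac13\|a\|_E\le\Big\|\sum_{i=1}^Ka_iv_{n_i}\Big\|\le3\|a\|_E
 \qquad\text{whenever }K\le n_1<\cdots<n_K.
\end{equation}
\end{proposition}

We will use Krivine's theorem for lattices \cite{Kri} (see also \cite{Sch}). If $q$ is the supremum of the $r$ for which the upper bound in \eqref{eq:exponent} holds, or the infimum of the $s$ for which the lower bound holds, then the lattice contains disjoint vectors spanning $\ell^q_k$ almost isometrically, for every $k$.

\begin{proof}
Let $(\lambda_d)$ be the terminal sequence. For each $m$, let $y_m$ be an array satisfying \eqref{eq:tower} for $\lambda^m$. The growth function of $\|\cdot\|_{\lambda^m}$ is $\pair{\lambda^m}{\log n}$. Lemma \ref{lem:eigen}, applied to this single norm, gives a unit vector $u_m\ge0$, supported in $[0,1)^m$, with
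\[
 \|A_{d,k}u_m-k^{\lambda_d}u_m\|_{\lambda^m}\le1/m\qquad\text{for }d\le m\text{ and }k\in\{2,3\}.
\]

\subsubsection*{The lattice $E$}
Fix $D$. For $x\in c_{00}(\Z^D)$ and a convex $1$-Lipschitz function $\phi$ on $X$, define another such function by
\[
 (S(x)\phi)(\xi):=\lim_m\phi\big(\xi+y_m[x\circledast u_m]\big),\qquad\xi\in X.
\]
Here $\phi$ is extended to ultrapowers as in Section \ref{sec:duality}. The map $S(x)$ preserves inequalities between functions, and $S(0)$ is the identity.

By \eqref{eq:array} and \eqref{eq:tower}, the function $\psi_m(w):=\phi(\xi+y_m[w])$ is convex, invariant under admissible maps and $4$-Lipschitz, and it respects restrictions. Thus $x\mapsto(S(x)\phi)(\xi)$ respects restrictions, and Lemma \ref{lem:merge} gives
\begin{equation}\label{eq:S}
 S(x)=S(\|x\|_{\lambda^D}e_0)\qquad\text{for }x\ge0.
\end{equation}
For $x_1,\ldots,x_K\in c_{00}(\Z^D)$, put
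\[
 N(x_1,\ldots,x_K):=\big(S(x_1)\cdots S(x_K)\|\cdot\|\big)(0).
\]
On vectors with prescribed finite supports, this is an iterated limit of seminorms $x\mapsto\|Tx\|_X$ with $T$ linear. It respects restrictions, and it is at least $1$ on each unit vector. So $N$ is a norm that is finitely representable in $X$.

Define $\|a\|_E:=N(|a_1|e_0,\ldots,|a_K|e_0)$. This is a spreading lattice norm that does not depend on $D$. By \eqref{eq:S},
\[
 N(|x_1|,\ldots,|x_K|)=\big\|(\|x_i\|_{\lambda^D})_{i=1}^K\big\|_E.
\]
Remark \ref{rem:restr} now shows that $E(\ell_{\lambda^D})$ is representable in $X$ for every $D$.

If $E$ contains almost isometric disjoint copies of $\ell^q_k$ for all $k$, then $E(\ell_{\lambda^D})$ contains almost isometric copies of $\ell^q_k(\ell_{\lambda^D})$. Thus $(\lambda^D,1/q)\in\Sigma_{D+1}(X)$ for all $D$, and hence $q=p$. By Krivine's theorem for lattices, $E$ has exponent $p$.

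\subsubsection*{The sequence $(v_n)$}
Writing out the limits in the definition of $S$, we find an ultrafilter $\V$ on a countable bounded subset of $X$ such that
\[
 (S(ce_0)\phi)(\xi)=\lim_{v\to\V}\phi(\xi+cv)\qquad\text{for all }c\in\R.
\]
The inequality $S(0)\phi\le S(e_0)\phi$, applied to $\phi=\pm x^*$, shows that $v$ tends weakly to zero along $\V$.

For $a\in[-1,1]^k$, put $\phi_a:=S(a_1e_0)\cdots S(a_ke_0)\|\cdot\|$, with $\phi_a:=\|\cdot\|$ if $k=0$. By compactness, we can choose $v_n$ inductively so that
\[
 \big|\phi_a(\xi+cv_n)-(S(ce_0)\phi_a)(\xi)\big|\le\tfrac1{10}2^{-n}
\]
whenever $k\le n$, $|c|\le1$ and $\xi=\sum_{i<n}c_iv_i$ with $|c_i|\le1$. The closed span of our countable set has separable dual, so we can also make $(v_n)$ weakly null.

If $\|a\|_\infty=1$ and $K\le n_1<\cdots<n_K$, telescoping shows that $\|\sum_ia_iv_{n_i}\|$ differs by at most $\frac1{10}$ from $N(a_1e_0,\ldots,a_Ke_0)\ge1$. Together with \eqref{eq:abs}, this proves \eqref{eq:model}.
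\end{proof}

\section{From spreading models to subspaces}

In a general Banach space, the restriction $K\le n_1$ in \eqref{eq:model} cannot be removed by passing to a subsequence, as Tsirelson's space shows. Under UMD it can. The proof naturally produces the reversed norm
\[
 \|(a_1,\ldots,a_K)\|_{\bar E}:=\|(a_K,\ldots,a_1)\|_E,
\]
which is again spreading and has the same exponent as $E$.

\begin{proposition}\label{prop:realise}
Let $E$ and $(v_n)$ be as in Proposition \ref{prop:spreading}. Then some subsequence of $(v_n)$ is equivalent to the unit vector basis of $\bar E$.
\end{proposition}

We recall the comparison theorem for tangent sequences (\cite{McC}; see \cite[Section 4.4]{HNVW}). Let $(d_i)$ and $(d_i')$ be martingale difference sequences in a UMD space, for the same filtration. If $d_i$ and $d_i'$ have the same conditional distribution given the past, for each $i$, then $\sum_id_i$ and $\sum_id_i'$ have comparable $L^2$ norms, with constants depending only on the UMD constant.

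\begin{proof}
Fix a large $C$. The implicit constants below do not depend on $C$. Call a finite set $\{n_1<\cdots<n_K\}$ \emph{bad} if $\|\sum_ia_iv_{n_i}\|\notin[1/C,C]$ for some $a$ with $\|a\|_{\bar E}=1$. Since open sets are Ramsey \cite{GP}, there is an infinite $M\subseteq\N$ such that either no finite subset of $M$ is bad, or every infinite subset of $M$ has a bad initial segment. The first case proves the proposition. We assume the second and derive a contradiction.

\subsubsection*{Predictable coefficients}
The finite subsets of $M$ with no bad proper initial segment form a well-founded tree, whose leaves are bad. For each leaf $s$, fix a witness $a(s)\in[-1,1]^\N$, padded with zeros. Let $\chi(s)\in\{0,1\}$ record which of the two bounds fails. Extend $a$ and $\chi$ recursively to the other vertices $t$, by taking coordinatewise limits over the successors $t\cup\{n\}$ along a free ultrafilter on $M$.

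Let $\eta>0$ be small, depending on $C$. Keep only those successors $t'$ of $t$ for which
\[
 \chi(t')=\chi(t),\qquad|a_i(t')-a_i(t)|\le\eta4^{-|t|}\quad\text{for }i\le|t|+1.
\]
Each vertex that is not a leaf retains infinitely many successors. For a remaining leaf $s=\{n_1<\cdots<n_K\}$, put $b_i:=a_i(\{n_1,\ldots,n_{i-1}\})$. Then $|b_i|\le1$ and $\sum_i|b_i-a_i(s)|\le2\eta$. Consequently, $\frac12\le\|b\|_{\bar E}\le2$, and the vector $T:=\sum_ib_iv_{n_i}$ satisfies
\begin{equation}\label{eq:bad}
 \|T\|\ge C-1\ \text{ for all leaves},\qquad\text{or}\qquad\|T\|\le2/C\ \text{ for all leaves}.
\end{equation}

\subsubsection*{A random walk}
Fix a large integer $L$. We construct a walk whose states are pairs $(t,g)$, where $t$ is a vertex and $0\le g\le L+2|t|$. It starts at $(\varnothing,0)$ and stops when $t$ is a leaf.

Suppose that the walk is at $(t,g)$ after $j$ moves. It draws an integer $n$ at random from a finite set $B$ of integers $n>j$ for which $t\cup\{n\}$ is a successor of $t$. The distribution is chosen, by Mazur's lemma, so that $\|\E v_n\|\le\eta2^{-j}$. Then a fair coin is tossed. If $\theta_j=1$, the walk \emph{takes} $n$ and moves to $(t\cup\{n\},0)$. If $\theta_j=-1$, it \emph{skips} $n$ and moves to $(t,g+1)$. When $g=L+2|t|$, taking is \emph{forced}.

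The order in which the sets $B$ are chosen is essential. We first construct the entire continuation that follows a skip, which is the same for all $n$. We then choose $B$ beyond all integers occurring in that continuation. Only then do we construct the continuations that follow a take. Each of these finitely many continuations starts from a vertex of smaller rank, or from the same vertex with larger $g$. Thus the recursion is well-founded and produces a finite decision tree.

\subsubsection*{The martingale transform}
Let $\xi_j:=a_{|t|+1}(t)v_n$ be the vector drawn at move $j$, with $\xi_j:=0$ if the move is forced or the walk has stopped. Let $\xi_j^0$ be $\xi_j$ minus its conditional expectation given the earlier moves. Then $\xi_0^0,\theta_0\xi_0^0,\xi_1^0,\theta_1\xi_1^0,\ldots$ is a martingale difference sequence. Hence
\[
 T^0:=\tfrac12\sum_j(\xi_j^0+\theta_j\xi_j^0)\qquad\text{and}\qquad
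 S^0:=\tfrac12\sum_j(\xi_j^0-\theta_j\xi_j^0)
\]
have $L^2$ norms within a factor $\beta$ of each other.

The sum of the taken vectors is $T$. Let $S$ be the sum of the skipped ones. A forced move with $|t|=i$ occurs with probability at most $2^{-L-2i}$, so
\[
 \|S-S^0\|_{L^2}+\|T-T^0\|_{L^2}\lesssim\eta+2^{-L/2}.
\]
It therefore suffices to prove that $\|S\|_{L^2}\approx1$. For small $\eta$ and large $L$, this gives $\|T\|_{L^2}\approx1$, contradicting \eqref{eq:bad} when $C$ is large.

\subsubsection*{The skipped vectors}
By construction, the skipped integers strictly decrease along the walk. If there are $K$ of them, the last is drawn after at least $K-1$ moves, so it is at least $K$. Thus \eqref{eq:model} applies to $S$. Let $\gamma_i$ be the number of skips immediately preceding the $i$th take. Indexing the basis of $\bar E$ by a finite set of pairs $(i,g)$ in lexicographic order, we obtain
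\[
 \|S\|\approx\Big\|\sum_ib_i\sum_{g=1}^{\gamma_i}e_{i,g}\Big\|_{\bar E}.
\]
Here $b_i$ is determined by the walk up to the $(i-1)$th take. Conditionally on this past, $\gamma_i$ has a fixed truncated geometric distribution. After the walk stops, we put $b_i:=0$ and extend $(\gamma_i)$ by independent variables with these distributions.

The space $\bar E$ is UMD. Inserting independent signs and applying the comparison theorem, we may replace $(\gamma_i)$ by independent copies $(\gamma_i')$ that are also independent of $b$. Fix $b$. Since $\mathbb P(\gamma_i'\ge1)=\frac12$, Jensen's inequality bounds the expected norm from below by $\frac12\|b\|_{\bar E}$.

For the upper bound, let $\bar E$ satisfy a lower $q$-estimate, $2\le q<\infty$. Distributing the indices independently and uniformly among $2^g$ classes shows that the restriction of $b$ to one class has $L^q(\bar E)$ norm $\lesssim2^{-g/q}\|b\|_{\bar E}$. Since $\mathbb P(\gamma_i'\ge g)\le2^{-g}$, it follows that
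\[
 \Big\|\sum_ib_i\sum_{g=1}^{\gamma_i'}e_{i,g}\Big\|_{L^2(\bar E)}
 \le\sum_{g\ge1}\big\|(b_i\one_{\{\gamma_i'\ge g\}})_i\big\|_{L^q(\bar E)}
 \lesssim\sum_{g\ge1}2^{-g/q}\|b\|_{\bar E}.
\]
As $\|b\|_{\bar E}\approx1$, we conclude that $\|S\|_{L^2}\approx1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $p$ from Proposition \ref{prop:terminal}, and apply Propositions \ref{prop:spreading} and \ref{prop:realise} to $X$ and to $X^*$. This gives the two subspaces. The dual of the subspace of $X^*$ is a quotient of $X$, and its dual basis is subsymmetric with exponent $p$.
\end{proof}

\part{Non-compact operators}\label{part:3}

\section{Upper estimates in quotients of $L^t$}

We write $L^t:=L^t(0,1)$. A sequence $(y_n)$ has an \emph{upper $\ell^q$ estimate} if $\|\sum_na_ny_n\|\lesssim\|a\|_{\ell^q}$. A basis of exponent $q$ has an upper $\ell^r$ estimate for every $r<q$. In the following situation, another sequence attains the endpoint.

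\begin{proposition}\label{prop:endpoint}
Let $2<t<\infty$, and let $Z$ be a quotient of $L^t$ that contains a subsymmetric basic sequence of exponent $q$. Then $Z$ contains a normalised sequence with an upper $\ell^q$ estimate.
\end{proposition}

\begin{proof}
Since $Z$ has type $2$ and cotype $t$, we have $2\le q\le t$. Let $Q:L^t\to Z$ be the quotient map. The implicit constants below do not depend on $M$ or $i$.

\subsubsection*{Finite upper estimates}
Let $(e_j)$ be the basic sequence, and give its span an equivalent spreading lattice norm $\|\cdot\|_W$. Then
\[
 h(k):=\log_2\|e_1+\cdots+e_{2^k}\|_W-k/q=o(k).
\]
For $M\in\N$, choose $k\ge0$ maximising $h(k)-k/M$, so that $h(k+i)\le h(k)+1$ for $0\le i\le M$. Let $(w_n^M)_n$ be the normalised sums of consecutive blocks of $2^k$ basis vectors. This sequence is weakly null, and
\[
 \Big\|\sum_{n\in B}w_n^M\Big\|\lesssim2^{i/q}\qquad\text{if }|B|=2^i,\quad0\le i\le M.
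\]

\subsubsection*{Liftings}
Fix $i\le M$, and put $N:=2^i$ and $I:=\{1,\ldots,N\}$. The element $\sum_{j\in I}w^M_{n_j}$ of $Z^I$ lifts to some $g\in(L^t)^I$ with $\|g\|\lesssim N^{1/q}$. Let
\[
 g_j:=(\mathrm{Id}-P_j)\prod_{l\ne j}P_l\,g.
\]
This is a weakly null function of $n_j$ alone, and $Qg_j=w^M_{n_j}$ in $Z^I$. By Theorem \ref{thm:Pisier}, $\|\sum_jg_j\|\lesssim N^{1/q}$. Applying the projections $P_j$ gives the same bound for subsums, and hence for sums with arbitrary signs. By Khintchine's inequality,
\[
 \lim_{n_1}\cdots\lim_{n_N}\Big\|\sum_j|g_j(n_j)|^2\Big\|_{t/2}\lesssim N^{2/q}.
\]
Let $\rho_j$ be the weak limit of $|g_j(n)|^2$ in $L^{t/2}$. Since $t\ge2$, and by weak lower semicontinuity, we deduce that
\[
 \sum_j\|g_j\|^t\lesssim N^{t/q},\qquad\Big\|\sum_j\rho_j\Big\|_{t/2}\lesssim N^{2/q}.
\]

Put $f_n^{M,i}:=N^{-1}\sum_jg_j(n)$, so that $|f_n^{M,i}|^2\le N^{-1}\sum_j|g_j(n)|^2$. Along $\U$, this sequence is weakly null and $Qf_n^{M,i}-w_n^M\to0$ in norm. The dyadic conditional expectations $\E_k$ have finite rank. Hence, uniformly in $k$,
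\begin{equation}\label{eq:lift}
 \lim_n\|f_n^{M,i}\|_t\lesssim2^{i(1/q-1/t)},\qquad
 \lim_n\big\|\E_k|f_n^{M,i}|^2\big\|_{t/2}\lesssim2^{i(2/q-1)}.
\end{equation}

\subsubsection*{The diagonal sequence}
Let $k_0:=0$. Given $k_{M-1}$, choose first $n(M)$ and then $k_M>k_{M-1}$ so that, for all $i\le M$, the functions $d^{M,i}:=(\E_{k_M}-\E_{k_{M-1}})f^{M,i}_{n(M)}$ satisfy
\[
 \|Qd^{M,i}-w^M_{n(M)}\|\le2^{-M},\qquad
 \|d^{M,i}\|_t\lesssim2^{i(1/q-1/t)},\qquad
 \big\|\E_{k_{M-1}}|d^{M,i}|^2\big\|_{t/2}\lesssim2^{i(2/q-1)}.
\]
This is possible by \eqref{eq:lift} and the preceding observations. We claim that $z_M:=w^M_{n(M)}$ has an upper $\ell^q$ estimate.

Let $a$ be finitely supported with $\|a\|_{\ell^q}\le1$. For $a_M\ne0$, define $i(M)\ge0$ by $2^{-i(M)-1}<|a_M|^q\le2^{-i(M)}$. The terms with $i(M)>M$ contribute at most $\sum_M2^{-M/q}$ to the norm of $\sum_Ma_Mz_M$. For the others, we replace $z_M$ by $Qd_M$, where $d_M:=d^{M,i(M)}$, at a total cost of at most $1$. The $d_M$ are martingale differences, and
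\[
 |a_M|^t\|d_M\|_t^t\lesssim|a_M|^q,\qquad
 |a_M|^2\big\|\E_{k_{M-1}}|d_M|^2\big\|_{t/2}\lesssim|a_M|^q.
\]
Burkholder's inequality \cite{Burk73}, followed by the triangle inequality in $L^{t/2}$, gives
\[
 \Big\|\sum_Ma_Md_M\Big\|_t\lesssim\Big(\sum_M|a_M|^t\|d_M\|_t^t\Big)^{1/t}
 +\Big\|\sum_M|a_M|^2\,\E_{k_{M-1}}|d_M|^2\Big\|_{t/2}^{1/2}\lesssim1.\qedhere
\]
\end{proof}

\section{The scalar-plus-compact problem}

We write $\bddlin(X)$ and $\cpt(X)$ for the bounded and the compact operators on $X$.

\begin{theorem}\label{thm:operators}
Let $X$ be an infinite-dimensional Banach space of one of the following kinds:
\begin{enumerate}[\rm(a)]
\item\label{it:sub} a subspace of $L^t$, where $1\le t<\infty$;
\item\label{it:quot} a quotient of $L^t$, where $1<t<\infty$;
\item\label{it:sat} a UMD space such that every infinite-dimensional subspace of $X$ and of $X^*$ contains a copy of some $\ell^q$.
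\end{enumerate}
Then there are $p\in[1,\infty)$ and an isomorphic embedding $a\mapsto T_a$ of $\ell^\infty$ into $\bddlin(X)$, such that each $T_a$ factors through $\ell^p$, and $T_a$ is compact if and only if $a\in c_0$.

In particular, $X$ does not have the scalar-plus-compact property, and $\cpt(X)$ is not complemented in $\bddlin(X)$. In case \eqref{it:sat}, the same space $\ell^p$ is isomorphic to a subspace and to a quotient of $X$.
\end{theorem}

\begin{lemma}\label{lem:pair}
Let $1<p<\infty$. Suppose that $X$ contains a normalised sequence $(y_n)$ with an upper $\ell^p$ estimate, and $X^*$ contains a normalised sequence $(x_n^*)$ with an upper $\ell^{p'}$ estimate. Then an embedding as in Theorem \ref{thm:operators} exists.
\end{lemma}

\begin{proof}
Both sequences are weakly null, so we may assume that $(y_n)$ is basic. Let $y_n^*\in X^*$ be uniformly bounded extensions of its coordinate functionals. The maps $x\mapsto(x_n^*(x))_n$ and $e_n\mapsto y_n$ are bounded from $X$ to $\ell^p$ and from $\ell^p$ to $X$, respectively. Hence
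\[
 T_ax:=\sum_na_nx_n^*(x)y_n
\]
factors through $\ell^p$ and satisfies $\|T_a\|\lesssim\|a\|_\infty$. It is compact if $a\in c_0$.

Conversely, $T_a^*y_n^*=a_nx_n^*$, so $\|T_a\|\gtrsim\|a\|_\infty$. If $T_a$ is compact, then $(a_nx_n^*)$ is relatively compact and weakly null, so $a_n\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operators}]
We first note that a space with an unconditional basis of exponent $p$ contains no $\ell^q$ with $q\ne p$. Indeed, a copy of $\ell^q$ would yield a block sequence equivalent to its basis, contradicting \eqref{eq:exponent}.

In case \eqref{it:sat}, the subspaces given by Theorem \ref{thm:main} therefore contain $\ell^p$ and $\ell^{p'}$, respectively. So $\ell^p$ is a subspace and a quotient of $X$, and Lemma \ref{lem:pair} applies.

Consider case \eqref{it:sub} with $1<t<2$, and take $p$ from Theorem \ref{thm:main}. By \cite{Ald,KM}, every infinite-dimensional subspace of $L^t$ contains some $\ell^q$. Hence the subspace of exponent $p$ contains $\ell^p$. The dual $X^*$ is a quotient of $L^{t'}$ and has a subspace of exponent $p'$. Proposition \ref{prop:endpoint} gives a normalised sequence in $X^*$ with an upper $\ell^{p'}$ estimate, and Lemma \ref{lem:pair} applies again.

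If $t\ge2$, then $X$ contains a complemented copy of $\ell^2$ or $\ell^t$ by \cite{KP}, which also gives the hypothesis of Lemma \ref{lem:pair}. If $t=1$ and $X$ is reflexive, then $X$ embeds into $L^r$ for some $r\in(1,2)$ by \cite{Ros}. If $t=1$ and $X$ is not reflexive, then it contains a complemented copy of $\ell^1$ by \cite{KP}, and we use the diagonal operators on that copy.

In case \eqref{it:quot}, the dual $X^*$ is a subspace of $L^{t'}$. We have just verified the hypothesis of Lemma \ref{lem:pair} for $X^*$, and this hypothesis is self-dual for reflexive spaces.

In all cases, $\bddlin(X)/\cpt(X)$ is infinite-dimensional and $\cpt(X)$ contains $c_0$. The latter property implies that $\cpt(X)$ is uncomplemented in $\bddlin(X)$, by \cite{Emm,John}.
\end{proof}

Case \eqref{it:sat} includes all UMD spaces that are stable together with their duals, by \cite{KM}. Without any hypothesis beyond UMD, we miss only the endpoint:

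\begin{corollary}\label{cor:all}
Every infinite-dimensional UMD space $X$ admits normalised weakly null sequences $(y_n)$ in $X$ and $(x_n^*)$ in $X^*$ such that
\[
 \Big\|\sum_na_n\,x_n^*\otimes y_n\Big\|_{\bddlin(X)}\le C_u\|a\|_{\ell^u}\qquad\text{for every }u\in[1,\infty).
\]
\end{corollary}

\begin{proof}
Take the two bases from Theorem \ref{thm:main}. For $r<p<s$, they define bounded operators $X\to\ell^s$ and $\ell^r\to X$. Choose $r$ and $s$ with $1/r-1/s\le1/u$, and apply H\"older's inequality.
\end{proof}

\begin{remark}\label{rem:complex}
Theorem \ref{thm:operators} also gives complex-linear operators $T_a$ on a complex space whose underlying real space satisfies its hypotheses. Each real functional $x_n^*$ is the real part of a complex one, and upper $\ell^p$ estimates extend to complex coefficients at the cost of a factor $2$. Thus the proof of Lemma \ref{lem:pair} applies. For non-reflexive subspaces of $L^1$, one uses the complex form of the theorem in \cite{KP}.
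\end{remark}

\begin{remark}
We do not know whether every UMD space with a subsymmetric basis of exponent $p$ contains a normalised sequence with an upper $\ell^p$ estimate. By Theorem \ref{thm:main} and Lemma \ref{lem:pair}, a positive answer would show that no infinite-dimensional UMD space has the scalar-plus-compact property. A counterexample would in particular have to contain, or have a dual that contains, a space with a subsymmetric basis and no copy of any $\ell^q$.
\end{remark}

\end{document}
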